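# The Cherenkov threshold as a virtual level. Dressed one-particle states of the massless Nelson model at large momenta

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a nonrelativistic particle coupled to a massless scalar field in three dimensions, with or without an ultraviolet cutoff. For every nonzero coupling we show that there is no Cherenkov threshold: *(1)* the group velocity is strictly below the speed of the bosons at every total momentum $P$; *(2)* dressed one-particle states exist at the bottom of the spectrum whenever $|P|$ lies outside a set of logarithmic capacity zero, and they realize every subluminal velocity; *(3)* with an ultraviolet cutoff, the energy equals $|P|-(\gamma+o(1))\ln|P|$ at large $P$, with an explicit $\gamma>0$.

The mechanism is a two-dimensional virtual level in the direction of emission of the bosons.

## 1. Introduction

A charge which outruns light in a medium radiates. This was observed by Pavel Cherenkov in 1934 and explained three years later by Ilya Frank and Igor Tamm. In quantum theory the effect is visible in the joint spectrum of energy and momentum: above a critical momentum, the mass shell of the particle enters the continuum. A basic model of this situation is due to Edward Nelson [16]. At total momentum $P\in\mathbb R^3$ its Hamiltonian is

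$$
\tfrac12(P-P_{\rm b})^2+H_{\rm b}+g\,\phi(v),\qquad v(k)=\varrho(|k|)\,|k|^{-1/2}. \tag{1.1}
$$

Here $H_{\rm b}$ and $P_{\rm b}$ are the energy and the momentum of the bosons, $\phi$ is the field operator, and $\varrho$ is a form factor which does not vanish near the origin. The mass of the particle and the speed of the bosons equal one.

Let $E(P)$ be the bottom of the spectrum of (1.1). A stable particle of momentum $P$ should have three properties:

*(P1) The group velocity satisfies $|\nabla E(P)|<1$;*

*(P2) Emission costs energy: $E(P-k)+|k|-E(P)\ge c|k|$ for all $k$, with some $c>0$;*

*(P3) There is a ground state, possibly after passing to a non-Fock representation.*

If $g=0$, then $E(P)=P^2/2$ for $|P|\le1$ and $E(P)=|P|-1/2$ for $|P|\ge1$. Thus (P1)–(P3) hold for $|P|<1$ and fail for $|P|>1$. One might expect a weak coupling merely to shift this threshold. We will see that any coupling removes it.

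The explanation comes from the theory of virtual levels. Boussaïd and Comech [2] examine a threshold by asking whether the resolvent has a limit there, as a map into a suitably enlarged space. At a virtual level it has none, and arbitrarily weak perturbations pull eigenvalues out of the threshold. The basic example is the Laplacian in the plane [21], whose resolvent diverges logarithmically.

This example is hidden in (1.1). A particle with velocity $u$ pays the energy $D_u(k)=|k|-u\cdot k+k^2/2$ for emitting a boson. To first order in $g$ it is surrounded by the cloud $-gD_u^{-1}v$. For $\varrho\equiv1$, the energy of this cloud is $g^2$ times

$$
\int_{\mathbb R^3}|k|\,\big|D_u^{-1}v\big|^2dk=\int_{\mathbb S^2}\frac{2\,d\hat k}{1-u\cdot\hat k}=\frac{4\pi}{|u|}\ln\frac{1+|u|}{1-|u|}. \tag{1.2}
$$

Near the direction of $u$, the denominator $1-u\cdot\hat k$ is to leading order $1-|u|+\theta^2/2$, with $\theta\in\mathbb R^2$ the angle of emission. So (1.2) behaves like the planar Green function: as $|u|\to1$, the resolvent $D_u^{-1}$ has no limit as a map into the space of clouds of finite energy.

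To obtain a proof for all $g$, we compare the operator with a reference operator tied to it by a finite rank construction. We compress the full emission operator to the line spanned by a ground state. This compression is exactly $D_u(k)$, with $u$ the true velocity. It bounds the true cloud from below, which gives (P1) and (P2). It also approximates the cloud up to a square-integrable error, which gives (P3). The coupling in (1.1) is not relatively compact, so the theorems of [2] do not apply directly.

We turn to earlier work. Fröhlich [8, 9] showed that the ground states of (1.1) have to be sought in a coherent representation determined by $\nabla E(P)$. This representation is available only under (P1). The absence of ground states in Fock space at all momenta is due to Dam [4] and to Dam and Hinrichs [5]. Dressed states at weak coupling and small momentum were constructed by Pizzo [17] and, without the ultraviolet cutoff, by Bachmann, Deckert and Pizzo [1].

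The strongest existence result known to us is that of Dam and Hinrichs [6], which is related to work of Hasler and Siebert [12] on quantum electrodynamics. It allows arbitrary coupling and covers almost every $P$ in a region where the velocity is known in advance to be subluminal. The general source of such knowledge has been the bound $|\nabla E(P)|\le|P|$, which is of no use for $|P|\ge1$.

The region $|P|>1$ was studied by De Roeck, Fröhlich and Pizzo [7]. At weak coupling, and under regularity hypotheses, they showed that the embedded mass shell dissolves. Their theorem leaves open the possibility of a mass shell near the boundary of the spectrum.

For massive bosons in dimensions one and two, a virtual level keeps the mass shell isolated at all momenta [22, 15]. For the three-dimensional Fröhlich polaron, by contrast, Schmidt [20] recently proved that the shell ends at a finite momentum; see also [18]. In the classical counterpart of (1.1) there are solitons of every subluminal velocity [13].

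To our knowledge, the following questions have been open for every $g\ne0$:

- *Does the group velocity reach the speed of the bosons at a finite momentum?* It does not (Theorem 3.2).
- *Are there dressed one-particle states beyond the Cherenkov momentum?* There are, at all momenta whose length avoids a set of Hausdorff dimension zero (Theorem 4.2).
- *Does the energy approach a Cherenkov line $|P|+\mathrm{const}$?* With an ultraviolet cutoff, it falls below every such line logarithmically (Theorem 5.1).

We do not prove that the exceptional set in the second answer is empty, and we do not address uniqueness of the dressed states.

### 1.1. Notations

$\mathcal F$ is the bosonic Fock space over $L^2(\mathbb R^3)$, with vacuum $\Omega$ and pointwise annihilation operators $a(k)$. We set

$$
N=d\Gamma(1),\qquad H_{\rm b}=d\Gamma(|k|),\qquad P_{\rm b}=d\Gamma(k),\qquad \phi(h)=a(h)+a^*(h).
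$$

The space $\mathcal Q=\mathfrak D(|P_{\rm b}|)\cap\mathfrak D(H_{\rm b}^{1/2})$ carries its graph norm. For real $h\in L^2$, the Weyl operator $W(h)=e^{a^*(h)-a(h)}$ satisfies $W(h)^*a(k)W(h)=a(k)+h(k)$. It is bounded on $\mathcal Q$ if $h$ has compact support. We use the standard relations

$$
\|a(h)\Phi\|\le\big\||k|^{-1/2}h\big\|\,\|H_{\rm b}^{1/2}\Phi\|,\qquad \|a^*(h)\Phi\|^2=\|a(h)\Phi\|^2+\|h\|^2\|\Phi\|^2. \tag{1.3}
$$

$\mathbb B_R$ is the closed ball of radius $R$ in $\mathbb R^3$ centered at the origin, and $\omega_m(k)=\sqrt{k^2+m^2}$.

## 2. The Nelson model in coherent representations

### 2.1. Definitions

The following assumption is in force throughout.

**Assumption 1.** The coupling $g$ is real and nonzero. The function $\varrho:[0,\infty)\to[-1,1]$ is measurable, and $|\varrho|\ge1/2$ on $[0,\kappa]$ for some $\kappa\in(0,1]$.

No decay of $\varrho$ is required. For $m\ge0$ and $1\le\Lambda<\infty$, put $v_\Lambda=v\mathbb 1_{|k|\le\Lambda}$ and

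$$
H_{m,\Lambda}(P)=\tfrac12(P-P_{\rm b})^2+d\Gamma(\omega_m)+g\phi(v_\Lambda),\qquad E_{m,\Lambda}(P)=\inf\sigma(H_{m,\Lambda}(P)).
$$

By (1.3) and the Kato–Rellich theorem, this operator is selfadjoint and bounded below.

We need two spaces of real functions, extended by zero outside $\mathbb B_1$:

$$
\mathbf X=L^2(\mathbb B_1,dk)\hookrightarrow\mathbf F=L^2(\mathbb B_1,|k|\,dk).
$$

The embedding is dense. Elements of $\mathbf F\setminus\mathbf X$ are clouds with finite energy and infinitely many bosons.

The ultraviolet cutoff is removed by the Gross transformation, as in [16]. Fix $K\ge1$ so large that $\beta:=(32\pi g^2K^{-1/2})^{1/2}\le1/10$. For $K\le\Lambda\le\infty$, let

$$
B_\Lambda=-\frac{g\,v\,\mathbb 1_{K<|k|\le\Lambda}}{|k|+k^2/2},\qquad A=a(kB_\Lambda),\qquad c_\Lambda=g^2\int_{K<|k|\le\Lambda}\frac{v^2\,dk}{|k|+k^2/2}.
$$

For $P\in\mathbb R^3$ and $f\in\mathbf F$, put $\Pi=P-P_{\rm b}-\phi(kf)-\int kf^2dk$. Define on $\mathcal Q$ the form

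$$
\begin{aligned}
\mathfrak h_\Lambda(P,f)[\Phi]={}&\tfrac12\|\Pi\Phi\|^2+\int|k|\,\|(a(k)+f(k))\Phi\|^2dk+2g\operatorname{Re}\int_{|k|\le K}v(k)\langle\Phi,(a(k)+f(k))\Phi\rangle\,dk\\
&-2\operatorname{Re}\langle\Pi\Phi,A\Phi\rangle+\|A\Phi\|^2+\operatorname{Re}\langle\Phi,A\cdot A\,\Phi\rangle .
\end{aligned}\tag{2.1}
$$

**Lemma 2.1.**

1. *The form (2.1) is closed. After adding a multiple of $\|\Phi\|^2$ it is equivalent to $\|\Phi\|_{\mathcal Q}^2$, uniformly in $\Lambda$ and in $(P,f)$ from bounded subsets of $\mathbb R^3\times\mathbf F$.*
2. *It depends continuously on $(P,f,\Lambda)\in\mathbb R^3\times\mathbf F\times[K,\infty]$ in the norm of bounded forms on $\mathcal Q$.*
3. *If $f\in\mathbf X$ and $\Lambda<\infty$, it is the form of $W(f+B_\Lambda)^*H_{0,\Lambda}(P)W(f+B_\Lambda)+c_\Lambda$.*

*Proof.* One has $\||k|^{3/4}B_\infty\|\le\beta$. By (1.3) and Lemma A.1, the second line of (2.1) is bounded in absolute value by

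$$
2\beta\|\Pi\Phi\|\,\|H_{\rm b}^{1/2}\Phi\|+2\beta^2\|(H_{\rm b}+1)^{1/2}\Phi\|^2 .
$$

The two integrals in (2.1) add up to $\|H_{\rm b}^{1/2}\Phi\|^2+O(\|\Phi\|\,\|(H_{\rm b}+1)^{1/2}\Phi\|)$. Writing $\mathfrak q[\Phi]=\frac12\|\Pi\Phi\|^2+\|H_{\rm b}^{1/2}\Phi\|^2$, we get

$$
\big|\mathfrak h_\Lambda(P,f)[\Phi]-\mathfrak q[\Phi]\big|\le3\beta\,\mathfrak q[\Phi]+C\|\Phi\|^2, \tag{2.2}
$$

where $C$ depends only on $g$, $K$ and a bound for $\|f\|_{\mathbf F}$. Also $\|\phi(k_jf)\Phi\|\le2\|f\|_{\mathbf F}\|(H_{\rm b}+1)^{1/2}\Phi\|$. This proves Part 1. The same estimates, applied to differences, prove Part 2.

For Part 3, conjugation turns $P-P_{\rm b}$ into $\Pi-A-A^*$, because $B_\Lambda$ is even and its support is disjoint from that of $f$. Since $[\Pi_j,A_j]=a(k_j^2B_\Lambda)$,

$$
\tfrac12(\Pi-A-A^*)^2=\tfrac12\Pi^2-\Pi\cdot A-A^*\!\cdot\Pi+A^*\!\cdot A+\tfrac12(A\cdot A+A^*\!\cdot A^*)+\tfrac12\phi(k^2B_\Lambda)+\tfrac12\|kB_\Lambda\|^2 .
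$$

The term $\frac12\phi(k^2B_\Lambda)$, together with the term $\phi(|k|B_\Lambda)$ coming from $H_{\rm b}$, cancels the interaction with the modes $|k|>K$. The constants containing $B_\Lambda$ add up to $-c_\Lambda$. ∎

**Definition 2.2 (Dressed states).** Let $H(P,f)$ be the selfadjoint operator with the form $\mathfrak h_\infty(P,f)$, and let $E(P)=\inf\sigma(H(P,0))$. For $|u|<1$, set

$$
f_u(k)=-\frac{g\,v(k)}{|k|-u\cdot k}\,\mathbb 1_{|k|\le1}\in\mathbf F\setminus\mathbf X .
$$

A *dressed one-particle state* of momentum $P$ is an eigenvector of $H(P,f_u)$ with eigenvalue $E(P)$, where $u=\nabla E(P)$.

By Lemma 2.1 and the density of $\mathbf X$ in $\mathbf F$,

$$
\inf\sigma(H(P,f))=E(P)=\lim_{\Lambda\to\infty}\big(E_{0,\Lambda}(P)+c_\Lambda\big)\qquad\text{for all }f\in\mathbf F. \tag{2.3}
$$

The limit is locally uniform in $P$. Changing $K$ changes $E$ only by a constant.

*Remark 2.1.* Up to unitary equivalence and an additive constant, $H(P,0)$ is the operator (1.1) if $v\in L^2$, and it is Nelson's renormalized operator if $\varrho\equiv1$. The operator $H(P,f_u)$ is its version in Fröhlich's coherent representation. For $|u|=1$ one has $f_u\notin\mathbf F$, so (P1) is needed even to formulate (P3).

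### 2.2. Massive bosons and the rank one reference operator

The next lemma collects known facts.

**Lemma 2.3.** *Let $1\le\Lambda<\infty$.*

1. *For $m\ge0$, the function $E_{m,\Lambda}$ is radial, $E_{m,\Lambda}(P)-P^2/2$ is concave, and $E_{m,\Lambda}(P)\ge E_{m,\Lambda}(0)$.*
2. *$E_{m,\Lambda}\to E_{0,\Lambda}$ locally uniformly as $m\to0$.*
3. *For $m>0$, the bottom of the essential spectrum of $H_{m,\Lambda}(P)$ is*
$$
\Sigma_{m,\Lambda}(P)=\min_k\big(E_{m,\Lambda}(P-k)+\omega_m(k)\big).
$$
4. *Let $m>0$ and $E_{m,\Lambda}(P)<\Sigma_{m,\Lambda}(P)$. Let $\psi$ be a normalized ground state, with velocity $u=\langle\psi,(P-P_{\rm b})\psi\rangle$. Then $T(k)=H_{m,\Lambda}(P-k)+\omega_m(k)-E_{m,\Lambda}(P)$ is strictly positive, and*
$$
a(k)\psi=-g\,v_\Lambda(k)\,T(k)^{-1}\psi\quad\text{for almost every }k, \tag{2.4}
$$
$$
\langle\psi,T(k)\psi\rangle=\omega_m(k)-u\cdot k+\tfrac12k^2=:D(k). \tag{2.5}
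$$
*In particular,*
$$
E_{m,\Lambda}(P-k)\le E_{m,\Lambda}(P)-u\cdot k+\tfrac12k^2 . \tag{2.6}
$$

*Proof.* Concavity holds because $H_{m,\Lambda}(P)-P^2/2$ is affine in $P$. The inequality in Part 1 is due to Gross [11]. In Part 2, the operators decrease as $m\downarrow0$ and converge on a core of $H_{0,\Lambda}(P)$; Dini's theorem gives uniformity. Part 3 is the HVZ theorem, and (2.4) is the pull-through formula; for both, see [9, 15]. Finally, (2.5) and (2.6) follow from the identity

$$
H_{m,\Lambda}(P-k)=H_{m,\Lambda}(P)-k\cdot(P-P_{\rm b})+\tfrac12k^2 . \qquad ∎ \tag{2.7}
$$

By (2.3) and Part 2, we can fix masses $m_n>0$, $m_n\to0$, such that

$$
E_n:=E_{m_n,n}+c_n\to E\quad\text{locally uniformly as }n\to\infty. \tag{2.8}
$$

Hence $E$ also has the properties listed in Part 1.

We now compare $T(k)$ with its compression (2.5).

**Lemma 2.4.** *Let $T\ge\delta>0$ be selfadjoint, let $\psi$ be a unit vector in its form domain, and let $D=\langle\psi,T\psi\rangle$. Then*

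$$
\|T^{-1}\psi\|\ge\frac1D,\qquad\big\|(T^{-1}-\delta^{-1})\psi\big\|^2\le\frac{D-\delta}{\delta^3}.
$$

*Proof.* The spectral measure of $\psi$ is a probability measure on $[\delta,\infty)$ with mean $D$. Apply Jensen's inequality to $\lambda^{-2}$, and integrate the inequality $(\lambda^{-1}-\delta^{-1})^2\le(\lambda-\delta)\delta^{-3}$. ∎

## 3. The group velocity

Set

$$
\eta(R)=\kappa\exp\big(-48-2R/g^2\big).
$$

**Theorem 3.1 (Light bosons: isolated mass shell).** *For each $R>0$ there is $m_R>0$, depending only on $g,\kappa,R$, such that the following holds for $0<m\le m_R$, $1\le\Lambda<\infty$ and $P\in\mathbb B_R$.*

1. *$E_{m,\Lambda}(P)<\Sigma_{m,\Lambda}(P)$, and the velocity of each normalized ground state satisfies $|u|\le1-\eta(R)$.*
2. *$|E_{m,\Lambda}(P)-E_{m,\Lambda}(Q)|\le(1-\eta(R))|P-Q|$ for all $Q\in\mathbb B_R$.*
3. *$E_{m,\Lambda}(P-k)+|k|-E_{m,\Lambda}(P)\ge\eta(3R)|k|$ for all $k\in\mathbb R^3$.*

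Before proving this, we draw the consequence for massless bosons.

**Theorem 3.2 (Massless bosons: no Cherenkov threshold).** *For all $R>0$, all $P,Q\in\mathbb B_R$ and all $k\in\mathbb R^3$,*

$$
|E(P)-E(Q)|\le(1-\eta(R))\,|P-Q|,\qquad E(P-k)+|k|-E(P)\ge\eta(3R)\,|k| .
$$

*In particular, $E(P)-|P|$ is a strictly decreasing function of $|P|$, and $|\nabla E(P)|\le1-\eta(|P|)$ wherever the gradient exists.*

*Proof.* The number $m_R$ does not depend on $\Lambda$. So Theorem 3.1 applies to $E_n$ for all large $n$, and it remains to use (2.8). ∎

*Proof of Theorem 3.1.* In this proof we omit the indices $m,\Lambda$ from $H$, $E$ and $\Sigma$. Lemma 2.3, Part 3, gives

$$
E(P)\le E(P-k)+\omega_m(k)\quad\text{for all }P,k;\qquad\text{in particular,}\quad E(P)-E(0)\le\omega_m(P). \tag{3.1}
$$

We first bound the energy of the soft bosons, uniformly in the cutoff.

**Lemma 3.3.** *Every normalized ground state $\psi$ of $H(P)$ satisfies*

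$$
\int_{|k|\le\kappa}\omega_m(k)\|a(k)\psi\|^2dk\le2\omega_m(P)+16\pi g^2\kappa .
$$

*Proof.* Let $H_<=d\Gamma(\omega_m\mathbb 1_{|k|\le\kappa})$, and write

$$
H(P)=H_>(P)+\big(\tfrac12H_<+g\phi(v_\kappa)\big)+\tfrac12H_<,\qquad v_\kappa=v\mathbb 1_{|k|\le\kappa}.
$$

Completing the square bounds the middle term below by $-2g^2\|\omega_m^{-1/2}v_\kappa\|^2\ge-8\pi g^2\kappa$.

The operator $H_>(P)$ does not change the momenta $k_1,\dots,k_j$ of the bosons in $\mathbb B_\kappa$. For fixed values of these momenta, it acts as the compression of $H(P-k_1-\dots-k_j)$ to the states without such bosons. Hence $H_>(P)\ge\inf E=E(0)$. Now take the expectation in $\psi$ and use (3.1). ∎

The virtual level enters in the next lemma.

**Lemma 3.4.** *Let $|P|\le R$, $m\le R/4$ and $3m^{2/3}\le\eta(R)$. If $E(P)<\Sigma(P)$, then the velocity of each normalized ground state satisfies $1-|u|^2\ge2\eta(R)$.*

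*Proof.* By (2.4), (2.5) and Lemma 2.4, $\|a(k)\psi\|\ge|gv_\Lambda(k)|/D(k)$, where $D(k)>0$. On $\mathbb B_\kappa$ we have $\omega_mv^2\ge1/4$. So Lemma 3.3 yields

$$
\frac{g^2}4\int_{|k|\le\kappa}\frac{dk}{D(k)^2}\le2\omega_m(P)+16\pi g^2\kappa . \tag{3.2}
$$

Integration over the angles gives

$$
\int_{|k|\le\kappa}\frac{dk}{D(k)^2}=4\pi\int_0^\kappa\frac{r^2\,dr}{m^2+(1-|u|^2)r^2+r^2\sqrt{r^2+m^2}+r^4/4},
$$

with a positive denominator.

Let $\epsilon=\max(1-|u|^2,0)$. For $m^{2/3}\le r\le\kappa$ we have $m^2\le r^3$ and $m\le r\le1$, so the denominator is at most $r^2(\epsilon+3r)$. The integral is therefore at least

$$
\frac{4\pi}3\ln\frac{3\kappa}{\epsilon+3m^{2/3}} .
$$

Since $\omega_m(P)\le\pi R/3$ and $\kappa\le1$, inequality (3.2) shows that this logarithm is at most $48+2R/g^2$. Thus $\epsilon+3m^{2/3}\ge3\eta(R)$, and $\epsilon\ge2\eta(R)$. ∎

We now prove Part 1. Let $m$ be so small that Lemma 3.4 applies both with $R$ and with $2R$. Suppose that $E(P)=\Sigma(P)$ for some $P\in\mathbb B_R$. Then

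$$
E(P)=E(Q)+\omega_m(k),\qquad Q=P-k,
$$

for some $k$. Since $E(Q)\ge E(0)$, (3.1) gives $\omega_m(k)\le\omega_m(P)$. Hence $|Q|\le2R$.

By (3.1), for every $q$,

$$
E(Q-q)\ge E(P)-\omega_m(k+q)=E(Q)+\omega_m(k)-\omega_m(k+q). \tag{3.3}
$$

As $\omega_m$ is strictly subadditive, $E(Q-q)+\omega_m(q)>E(Q)$ for every $q$. So $E(Q)<\Sigma(Q)$, and $H(Q)$ has a normalized ground state. Let $u$ be its velocity.

Comparing (3.3) with (2.6) as $q\to0$ gives $u=k/\omega_m(k)$. Applying (2.6) once more,

$$
\omega_m(k)=E(Q+k)-E(Q)\le u\cdot k+\tfrac12k^2 .
$$

It follows that $m^2/\omega_m(k)\le k^2/2$, so $\omega_m(k)^3\ge2m^2$. Therefore

$$
1-|u|^2=\frac{m^2}{\omega_m(k)^2}\le m^{2/3}\le\frac{\eta(2R)}3 ,
$$

which contradicts Lemma 3.4. Thus $E<\Sigma$ on $\mathbb B_R$, and Lemma 3.4 gives $|u|\le1-\eta(R)$ there.

For Part 2, (2.6) now gives $E(P+q)\le E(P)+(1-\eta(R))|q|+q^2/2$ for all $P\in\mathbb B_R$ and all $q$. Apply this along finer and finer subdivisions of the segment joining $P$ and $Q$.

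For Part 3, decrease $m_R$ so that Part 2 also holds on $\mathbb B_{3R}$. This settles the case $|P-k|\le3R$. Otherwise $|k|>2R$, and

$$
E(P-k)\ge E(0)\ge E(P)-R\ge E(P)-|k|/2 .
$$

This completes the proof of Theorem 3.1. ∎

*Remark 3.1.* The divergence of the integral in (3.2) at $m=0$, $|u|=1$ is only logarithmic. If $\varrho$ vanishes at the origin like a positive power, the corresponding integral converges and this argument gives no information.

## 4. Dressed one-particle states

**Definition 4.1.** We call $P$ a *Dini point* if there are $u\in\mathbb R^3$ and a concave nondecreasing function $\varpi:[0,\infty)\to[0,\infty)$ with $\int_0^1\varpi(t)\,dt/t<\infty$ such that

$$
E(P+q)\ge E(P)+u\cdot q-|q|\,\varpi(|q|),\qquad|q|\le1 .
$$

Since $E(P)-P^2/2$ is concave, $E$ is differentiable at a Dini point, with $\nabla E(P)=u$. By Theorem 3.2, $|u|<1$.

**Theorem 4.2 (Dressed states at small and large momenta).**

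1. *At every Dini point $P$ there is a dressed one-particle state, and it belongs to $\mathfrak D(N^{1/2})$.*
2. *There is a set $\mathcal N\subset(0,\infty)$ of logarithmic capacity zero, hence of Hausdorff dimension zero, such that every $P$ with $|P|\notin\mathcal N$ is a Dini point.*
3. *For every $u$ with $|u|<1$ there is a Dini point $P_u$ with $\nabla E(P_u)=u$. One has $|P_u|\to\infty$ as $|u|\to1$.*

The idea of controlling the number of dressed bosons by a Taylor remainder of the energy comes from [12, 6]. The choice of momenta in Step 1 below is the test function device from the theory of viscosity solutions [3].

*Proof.* We prove Part 1 in four steps. Adding $t$ to $\varpi(t)$, we may assume that $\varpi(t)\ge t$. Put $R=|P|+1$ and $\eta=\eta(3R)$. Throughout, $n$ is large, and constants do not depend on $n$.

*Step 1: choice of the approximating momenta.* Let $\Theta(q)=4\int_0^{|q|}\varpi(t)\,dt$. By concavity, $\Theta(q)\ge2|q|\varpi(|q|)$. Moreover,

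$$
|\nabla\Theta(q)-\nabla\Theta(q')|\le12\,\varpi(|q-q'|). \tag{4.1}
$$

Indeed, let $|q|\ge|q'|>0$. Then $\varpi(|q|)-\varpi(|q'|)\le\varpi(|q-q'|)$. The unit vectors of $q$ and $q'$ differ by at most $\min(2,|q-q'|/|q'|)$, and $\varpi(|q'|)$ times this minimum is at most $2\varpi(|q-q'|)$.

Let $q_n$ minimize $E_n(P+q)-u\cdot q+\Theta(q)$ over $\mathbb B_1$. By (2.8), these functions converge uniformly. Their limit is at least $E(P)+q^2$ and equals $E(P)$ at $q=0$. Hence $q_n\to0$.

Set $P_n=P+q_n$ and $u_n=u-\nabla\Theta(q_n)$, so that $P_n\to P$ and $u_n\to u$. Minimality and (4.1) give

$$
E_n(P_n-k)-E_n(P_n)\ge-u_n\cdot k-12|k|\varpi(|k|),\qquad|k|\le\tfrac12 . \tag{4.2}
$$

By Theorem 3.1, the operator $H_{m_n,n}(P_n)$ has a normalized ground state $\psi_n$. Comparing (4.2) with (2.6) as $k\to0$ shows that its velocity is $u_n$.

*Step 2: the soft bosons.* Let $T_n(k)$ and $D_n(k)$ be as in Lemma 2.3, and put

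$$
\delta_n(k)=\inf\sigma(T_n(k)),\qquad d_n(k)=\omega_{m_n}(k)-u_n\cdot k .
$$

By Theorem 3.1, $\delta_n(k)\ge\eta|k|$ and $d_n(k)\ge\eta\,\omega_{m_n}(k)$. For $|k|\le1/2$, (4.2) and (2.5) give

$$
d_n-12|k|\varpi(|k|)\le\delta_n\le D_n=d_n+\tfrac12k^2 .
$$

Both $D_n-\delta_n$ and $|d_n-\delta_n|$ are thus at most $13|k|\varpi(|k|)$. By Lemma 2.4,

$$
\big\|(T_n(k)^{-1}-d_n(k)^{-1})\psi_n\big\|^2\le\frac{2(D_n-\delta_n)}{\delta_n^3}+\frac{2(d_n-\delta_n)^2}{d_n^2\delta_n^2}\le C\,\frac{\varpi(|k|)}{k^2}. \tag{4.3}
$$

Define

$$
f^{(n)}=-\frac{gv}{d_n}\mathbb 1_{|k|\le1}\in\mathbf X,\qquad W_n=W(f^{(n)}+B_n),\qquad\Phi_n=W_n^*\psi_n .
$$

Since $|f^{(n)}|\le C|k|^{-3/2}$, dominated convergence gives $f^{(n)}\to f_u$ in $\mathbf F$. By (2.4),

$$
b_n(k):=a(k)\Phi_n=-W_n^*\big(gv_n(k)T_n(k)^{-1}+f^{(n)}(k)+B_n(k)\big)\psi_n . \tag{4.4}
$$

Together with (4.3), this gives

$$
\|b_n(k)\|^2\le C\,\varpi(|k|)\,|k|^{-3},\qquad|k|\le\tfrac12 . \tag{4.5}
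$$

The right-hand side is integrable by the Dini condition.

*Step 3: compactness.* By Lemma 2.1, Part 3, and the inequality $|k|\le\omega_{m_n}(k)$,

$$
\mathfrak h_n(P_n,f^{(n)})[\Phi_n]\le E_n(P_n)\to E(P). \tag{4.6}
$$

So $\Phi_n$ is bounded in $\mathcal Q$, and $\int_{|k|\ge L}\|b_n\|^2dk\le C/L$ for $L>0$. With (4.5), we see that $b_n$ is bounded in $L^2(\mathbb R^3;\mathcal F)$. We also see that its norm outside the annulus $\mathbb A_L=\{1/L\le|k|\le L\}$ tends to zero as $L\to\infty$, uniformly in $n$.

Next, $T_n(k)^{-1}$ is bounded and Lipschitz in $k$ on each $\mathbb A_L$, uniformly in $n$. Indeed, (2.7) and Gross's inequality give, as forms,

$$
\pm(Q-P_{\rm b})_j\le H_{m_n,n}(Q)-E_{m_n,n}(0)+\tfrac12 .
$$

Take $Q=P_n-k$. For $k\in\mathbb A_L$ the right-hand side is at most $C_LT_n(k)$, because $T_n(k)\ge\eta/L$ and $E_n(P_n)-E_n(0)\le R$. Another use of (2.7) yields

$$
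\pm\big(T_n(k')-T_n(k)\big)\le C_L|k-k'|\,T_n(k),\qquad k,k'\in\mathbb A_L .
$$

Thus $\|T_n(k')^{-1}-T_n(k)^{-1}\|\le C_L'|k-k'|$.

For $n\ge L$, formula (4.4) therefore represents $b_n$ on $\mathbb A_L$ as a sum of three terms. Each is a fixed scalar $L^2$ function times a vector function which is bounded and Lipschitz, uniformly in $n$. Combining this with the tail estimates, we obtain

$$
\lim_{h\to0}\ \sup_n\int\|b_n(k+h)-b_n(k)\|^2dk=0 .
$$

By Lemma A.2, a subsequence of $\Phi_n$ converges in norm to a unit vector $\Phi$. As $\langle\Phi_n,N\Phi_n\rangle=\int\|b_n\|^2dk$ is bounded, $\Phi\in\mathfrak D(N^{1/2})$.

*Step 4: passage to the limit.* Since $\Phi_n$ is bounded in $\mathcal Q$, Lemma 2.1, Part 2, and (4.6) give

$$
\limsup_n\mathfrak h_\infty(P,f_u)[\Phi_n]\le E(P).
$$

A closed semibounded form is lower semicontinuous, so $\Phi\in\mathcal Q$ and $\mathfrak h_\infty(P,f_u)[\Phi]\le E(P)$. By (2.3), $\Phi$ is a ground state of $H(P,f_u)$. Part 1 is proved.

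We turn to Part 2. The origin is a Dini point, since $E\ge E(0)$. Write $E(P)=e(|P|)$, with $e$ an even function on $\mathbb R$. The function $s^2/2-e(s)$ is convex, so $\mu=1-e''$ is a nonnegative Radon measure. Define

$$
\mathcal N=\Big\{r>0:\ \int_{|s-r|\le1}\ln\frac1{|s-r|}\,d\mu(s)=\infty\Big\}.
$$

Locally, $\mathcal N$ is the set on which the logarithmic potential of a finite measure is infinite. It therefore has logarithmic capacity zero [19, Section 3.5].

Let $r=|P|>0$ lie outside $\mathcal N$. Then $\mu(\{r\})=0$, so $e'(r)$ exists, and

$$
e(r+t)\ge e(r)+e'(r)t-|t|\,\mu\big([r-|t|,r+|t|]\big).
$$

Take $t=|P+q|-r$. Then $|t|\le|q|$ and $|t-P\cdot q/r|\le q^2/(2r)$, while $|e'(r)|\le1$. So Definition 4.1 holds with $u=e'(r)P/r$ and

$$
\varpi(t)=\frac t{2r}+2\int_{|s-r|\le1}\frac{t}{t+|s-r|}\,d\mu(s).
$$

This function is concave and nondecreasing. It satisfies the Dini condition because $\int_0^1(t+a)^{-1}dt=\ln(1+1/a)$.

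For Part 3, note that $H_{\rm b}\ge|P_{\rm b}|$ implies $\frac12(P-P_{\rm b})^2+H_{\rm b}\ge|P|-\frac12$. By (2.2),

$$
E(P)\ge(1-3\beta)\big(|P|-\tfrac12\big)-C .
$$

Increasing $K$ makes $\beta$ arbitrarily small and changes $E$ only by a constant. Hence, for $|u|<1$, the function $E(P)-u\cdot P$ tends to $+\infty$ at infinity and attains its minimum at some $P_u$. This is a Dini point with $\varpi=0$. Theorem 3.2 gives $\eta(|P_u|)\le1-|u|$, so $|P_u|\to\infty$ as $|u|\to1$. ∎

## 5. The energy at large momenta

**Theorem 5.1 (Logarithmic departure from the Cherenkov line).** *Assume in addition that $v\in L^2(\mathbb R^3)$. Then*

$$
E(P)=|P|-(\gamma+o(1))\ln|P|\quad\text{as }|P|\to\infty,\qquad\gamma=2\pi g^2\int_0^\infty\varrho(r)^2dr .
$$

*Proof.* An additive constant is irrelevant, so we may take $E(P)=e(|P|)$ to be the bottom of the spectrum of (1.1). For $s=|u|\in(0,1)$,

$$
g^2\int\frac{v^2\,dk}{|k|-u\cdot k}=\frac\gamma s\ln\frac{1+s}{1-s}.
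$$

We have $\frac12(P-P_{\rm b})^2\ge u\cdot(P-P_{\rm b})-\frac12$. Completing the square in $d\Gamma(|k|-u\cdot k)+g\phi(v)$ then gives

$$
E(P)\ge u\cdot P-\frac12-\frac\gamma s\ln\frac{1+s}{1-s}.
$$

Choosing $u$ parallel to $P$ with $s=1-1/|P|$, we obtain

$$
e(r)\ge r-\gamma\ln r-C,\qquad r\ge2 . \tag{5.1}
$$

For the upper bound we use a product state of Pekar's type. The operators (1.1) are the fibers of

$$
\mathbb H=-\tfrac12\Delta_x+H_{\rm b}+g\phi(e^{-ik\cdot x}v)
$$

with respect to the total momentum $\mathbb P=-i\nabla_x+P_{\rm b}$. Therefore

$$
F(s):=\min_{t\ge0}\,(e(t)-st)=\inf_P\,(E(P)-u\cdot P)
$$

is a lower bound for the expectation of $\mathbb H-u\cdot\mathbb P$ in any normalized state.

Fix $\lambda>0$, and let $\varphi>0$ be the Gaussian with $\int e^{-ik\cdot x}\varphi^2dx=e^{-\lambda k^2}$. Take the state $e^{iu\cdot x}\varphi(x)\,W(f)\Omega$, where

$$
f=-\frac{g\,v\,e^{-\lambda k^2}}{|k|-u\cdot k}\,\mathbb 1_{|k|>\sigma}.
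$$

The expectation equals

$$
\tfrac12\|\nabla\varphi\|^2-\tfrac12s^2-g^2\int_{|k|>\sigma}\frac{v^2e^{-2\lambda k^2}}{|k|-u\cdot k}\,dk .
$$

Letting $\sigma\to0$, we find

$$
F(s)\le C_\lambda+\gamma_\lambda\ln(1-s),\qquad\gamma_\lambda=2\pi g^2\int_0^\infty\varrho(r)^2e^{-2\lambda r^2}dr .
$$

Now fix $\theta\in(0,1)$, let $r$ be large, and put $s=1-r^{-\theta}$. For $t\ge r$, (5.1) gives

$$
e(t)-st\ge t^{1-\theta}-\gamma\ln t-C>e(0).
$$

So the minimum defining $F(s)$ is attained at some $t_s<r$. Since $e(t)-t$ is decreasing by Theorem 3.2,

$$
e(r)-r\le e(t_s)-t_s\le F(s)\le C_\lambda-\theta\gamma_\lambda\ln r .
$$

Divide by $\ln r$, let $r\to\infty$, and then let $\theta\to1$ and $\lambda\to0$. ∎

*Remark 5.1.* The theorem says that $\int_0^r(1-e'(t))\,dt\sim\gamma\ln r$. On average, the speed falls short of one by $\gamma/|P|$. We do not claim that the pointwise bound $\eta(|P|)$ is optimal.

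## A. Appendix: two lemmas on Fock space

The first lemma goes back to Nelson [16].

**Lemma A.1.** *If $h,h'$ are supported in $\{|k|\ge1\}$, then*

$$
|\langle\Phi,a(h)a(h')\Phi\rangle|\le\big\||k|^{-1/4}h\big\|\,\big\||k|^{-1/4}h'\big\|\,\|(H_{\rm b}+1)^{1/2}\Phi\|^2 .
$$

*For $h,h'\notin L^2$, the left-hand side is defined by continuity.*

*Proof.* Let $N_1=d\Gamma(\mathbb 1_{|k|\ge1})\le H_{\rm b}$. Insert $(N_1+1)^{1/2}(N_1+1)^{-1/2}$ and apply the Cauchy–Schwarz inequality. It then suffices to show that

$$
\iint_{|k|,|k'|\ge1}|k|^{1/2}|k'|^{1/2}\big\|(N_1+1)^{-1/2}a(k)a(k')\Phi\big\|^2dk\,dk'\le\|H_{\rm b}^{1/2}\Phi\|^2 .
$$

On the subspace $N_1=n\ge2$, the left-hand side is the expectation of $(n-1)^{-1}\sum_{i\ne j}|k_i|^{1/2}|k_j|^{1/2}$, the sum running over these $n$ bosons. This expression is at most $\sum_i|k_i|$. ∎

The second lemma is a version of the compactness criteria of [10, 14].

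**Lemma A.2.** *Let $\Phi_n$ be unit vectors such that $b_n(k)=a(k)\Phi_n$ is bounded in $L^2(\mathbb R^3;\mathcal F)$, and suppose that*

$$
\lim_{L\to\infty}\sup_n\int_{|k|>L}\|b_n\|^2dk=0,\qquad\lim_{h\to0}\sup_n\int\|b_n(k+h)-b_n(k)\|^2dk=0 .
$$

*Then $\{\Phi_n\}$ is precompact in $\mathcal F$.*

*Proof.* The bound on $\langle\Phi_n,N\Phi_n\rangle$ gives $\sum_{j>J}\|\Phi_n^{(j)}\|^2\le C/J$, where $\Phi_n^{(j)}$ is the $j$-boson component. So it suffices to treat each component separately; the case $j=0$ is trivial.

For $j\ge1$, the $(j-1)$-boson component of $b_n(k)$ is $\sqrt j\,\Phi_n^{(j)}(k,\cdot)$. The hypotheses thus give uniform decay and uniform continuity under translations in the first variable. By symmetry the same holds in every variable. The Kolmogorov–Riesz theorem now applies in $L^2(\mathbb R^{3j})$. ∎

## References

[1] S. Bachmann, D.-A. Deckert, A. Pizzo, *The mass shell of the Nelson model without cut-offs*, J. Funct. Anal. 263 (2012), 1224–1282.

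[2] N. Boussaïd, A. Comech, *Virtual levels and virtual states of linear operators in Banach spaces. Applications to Schrödinger operators*, arXiv preprint (2021).

[3] M. G. Crandall, P.-L. Lions, *Viscosity solutions of Hamilton–Jacobi equations*, Trans. Amer. Math. Soc. 277 (1983), 1–42.

[4] T. N. Dam, *Absence of ground states in the translation invariant massless Nelson model*, Ann. Henri Poincaré 21 (2020), 2655–2679.

[5] T. N. Dam, B. Hinrichs, *Absence of ground states in the renormalized massless translation-invariant Nelson model*, Rev. Math. Phys. 34 (2022), 2250033.

[6] T. N. Dam, B. Hinrichs, *Non-Fock ground states in the translation-invariant Nelson model revisited non-perturbatively*, arXiv preprint (2023).

[7] W. De Roeck, J. Fröhlich, A. Pizzo, *Absence of embedded mass shells: Cerenkov radiation and quantum friction*, Ann. Henri Poincaré 11 (2010), 1545–1589.

[8] J. Fröhlich, *On the infrared problem in a model of scalar electrons and massless, scalar bosons*, Ann. Inst. H. Poincaré A 19 (1973), 1–103.

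[9] J. Fröhlich, *Existence of dressed one electron states in a class of persistent models*, Fortschr. Phys. 22 (1974), 159–198.

[10] M. Griesemer, E. H. Lieb, M. Loss, *Ground states in non-relativistic quantum electrodynamics*, Invent. Math. 145 (2001), 557–595.

[11] L. Gross, *Existence and uniqueness of physical ground states*, J. Funct. Anal. 10 (1972), 52–109.

[12] D. Hasler, O. Siebert, *Ground states for infrared renormalized translation-invariant non-relativistic QED*, arXiv preprint.

[13] A. Komech, H. Spohn, *Soliton-like asymptotics for a classical particle interacting with a scalar wave field*, Nonlinear Anal. 33 (1998), 13–24.

[14] O. Matte, *Continuity properties of the semi-group and its integral kernel in non-relativistic QED*, Rev. Math. Phys. 28 (2016), 1650011.

[15] J. S. Møller, *The translation invariant massive Nelson model: I. The bottom of the spectrum*, Ann. Henri Poincaré 6 (2005), 1091–1135.

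[16] E. Nelson, *Interaction of nonrelativistic particles with a quantized scalar field*, J. Math. Phys. 5 (1964), 1190–1197.

[17] A. Pizzo, *One-particle (improper) states in Nelson's massless model*, Ann. Henri Poincaré 4 (2003), 439–486.

[18] S. Polzer, *Lower bound on the energy-momentum relation of the polaron*, arXiv:2607.05286.

[19] T. Ransford, *Potential Theory in the Complex Plane*, Cambridge University Press, 1995.

[20] T. Schmidt, *The Fröhlich polaron at large total momentum in $d=3$*, arXiv:2610.16081.

[21] B. Simon, *The bound state of weakly coupled Schrödinger operators in one and two dimensions*, Ann. Physics 97 (1976), 279–288.

[22] H. Spohn, *The polaron at large total momentum*, J. Phys. A 21 (1988), 1199–1211.
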